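\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\wt}{\widetilde}

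\title{Weak existence and uniqueness for SDEs with fractional Brownian noise and arbitrary Borel drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation
\[
dX_t=b(t,X_t)\,dt+dW^H_t
\]
in $\R^d$, where $W^H$ is a fractional Brownian motion with any $H\in(0,1)$ and $b$ is an arbitrary Borel function. Call a solution subcritical if $\int_0^\cdot|b(r,X_r)|\,dr$ is H\"older continuous of some order larger than $H$. We prove that a subcritical solution exists locally in time if and only if the same integral, taken along the noise itself, has this property. We also prove that subcritical solutions are unique in law. No integrability of $b$ is assumed, and the law of the solution may be singular with respect to that of the noise. As an application we find, up to boundary cases, all $p,q$ for which every drift in $L_qL_p$ admits a local solution from almost every point. For $d\ge2$ this range is strictly larger than the range of Krylov and Butkovsky--Gallay. Outside it we construct a drift for which no solution starts from any point.
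\end{abstract}

\section{Introduction}

This article concerns weak solutions of the stochastic differential equation (SDE)
\begin{equation}\label{sde}
X_t=x+\int_0^t b_r(X_r)\,dr+W^H_t,\qquad t\in[0,1].
\end{equation}
Here $x\in\R^d$, $W^H$ is a $d$-dimensional fractional Brownian motion (fBm) with Hurst index $H\in(0,1)$, and $b\colon[0,1]\times\R^d\to\R^d$ is only assumed to be Borel. Let $\C^{H+}$ be the set of functions that are H\"older continuous of some order larger than $H$. We call a solution \emph{subcritical} if almost surely
\begin{equation}\label{subc}
\int_0^\cdot|b_r(X_r)|\,dr\in\C^{H+}.
\end{equation}
We show that a subcritical solution exists up to a positive stopping time if and only if \eqref{subc} holds near $t=0$ with $x+W^H$ in place of $X$ (Theorem~\ref{th:ex}). Subcritical solutions are unique in law (Theorem~\ref{th:un}). For $b\in L_qL_p:=L_q([0,1],L_p(\R^d))$ we deduce that a local solution exists for almost every $x$ if
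\begin{equation}\label{ae}
\max\Bigl(\frac1q,\ \frac{1-\kappa}{q}+\frac{\kappa}{p}\Bigr)<1-H,\qquad \kappa:=\min(Hd,1)
\end{equation}
(Theorem~\ref{th:ae}). A counterexample shows that, apart from boundary cases, \eqref{ae} and the condition \eqref{BG} below cover all exponents for which this is true (Theorem~\ref{th:no}).

The guiding heuristic of regularization by noise is that \eqref{sde} should be well posed when the drift term is smoother than the noise, so that the noise dominates at small scales; see \cite[Section~1.1]{GG}. Usually this heuristic serves to guess a function space for $b$, and each space then needs its own argument. Theorems~\ref{th:ex} and~\ref{th:un} show that, for weak solutions and with the drift measured in total variation, the heuristic is itself a theorem.

For Brownian noise, strong well-posedness goes back to Zvonkin \cite{Zv} and Veretennikov \cite{Ve} for bounded $b$, and to Krylov and R\"ockner \cite{KR} for $b\in L_qL_p$ with $2/q+d/p<1$. Weak well-posedness is known in Kato and Morrey classes \cite{BC,Jin,Kin}. The classical statement for a general Borel drift comes from Girsanov's theorem: solutions with $\int|b_r(X_r)|^2dr<\infty$ are unique in law, and one exists locally when this integral is finite along the noise \cite[Chapter~7]{LS}. Our first two theorems have the same form, but they do not rely on absolute continuity. This matters most for $H>1/2$, where even a bounded drift depending only on time can make the laws of $X$ and $x+W^H$ mutually singular.

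The fractional theory was developed in \cite{NO,CG,BNP,Le,GG,BLMy}, among other works. Extending a theorem of Krylov \cite{Kr}, Butkovsky and Gallay \cite{BG} proved that \eqref{sde} has a weak solution for all $x$ and all $b\in L_qL_p$ if
\begin{equation}\label{BG}
\frac{1-H}{q}+\frac{Hd}{p}<1-H.
\end{equation}
Under the opposite strict inequality they found a drift with no solution starting from the origin. This leaves three questions. Which individual drifts admit a solution? Is non-existence confined to exceptional initial points? Which solutions are unique? Existence beyond Krylov's range is also known under structural assumptions such as $\operatorname{div}b=0$ \cite{ZZ,HZ}; we make no such assumption.

The available uniqueness results for $H\ne1/2$ either use Girsanov's theorem or place $b$ in a subcritical function space. For $H<1/2$, Butkovsky, L\^e and Matsuda \cite{BLMa} proved strong well-posedness if
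\begin{equation}\label{LPS}
\frac1q+\frac{Hd}{p}<1-H
\end{equation}
and two further conditions needed for Girsanov's theorem hold; see also \cite{GY}. Butkovsky and Mytnik \cite{BM} proved weak uniqueness for $H<1/2$ and $b\in\C^\alpha$, $\alpha>\frac12-\frac1{2H}$, in a class of solutions defined by H\"older regularity of $X-W^H$. Lagelouze \cite{La} extended their method to time-dependent drifts and, for $\alpha>1-\frac3{4H}$, to $H\in(\frac12,\frac34)$. For bounded time-independent $b$, Butkovsky, Ling and Lucertini \cite{BLL} obtained weak uniqueness when $\frac12<H<\frac{1+\sqrt5}4$. Theorem~\ref{th:un} needs no function space and no restriction on $H$. Weak uniqueness for bounded drifts and under \eqref{LPS} are special cases of it (Remark~\ref{r:LPS}). Distributional drifts are not considered here.

The proofs rest on two new estimates: a localization lemma, which converts the pathwise bound \eqref{subc} into a deterministic Morrey bound on a large set, and a comparison of Feynman--Kac functionals which is uniform over all nonnegative potentials. The first is in the spirit of the truncation of Acerbi and Fusco \cite{AF}. We also use a finite parametrix expansion. Iterated Gaussian integration by parts of this type appears in \cite{Da,BNP}, and paying for a displacement of the solution by a Cameron--Martin shift is the idea behind Bismut's formula and the coupling in \cite{BM}. Our counterexample builds on the trapping drifts of \cite{Kr,BG}.

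\smallskip
Section~\ref{s:main} contains the statements and Section~\ref{s:proofs} the proofs. Three standard facts are collected in the Appendix.

\smallskip
\textbf{Convention on constants.} The letters $C,c$ denote positive constants that can differ between occurrences. Unless indicated otherwise, they depend only on $H$, $d$, the exponents, and the number $M$ in the statement being proved. The letter $\Xi$ is used in the same way for a random variable $\Xi\ge1$ which is a function of the noise and has finite moments of all orders.

\section{Main results}\label{s:main}

All filtrations satisfy the usual conditions. As in \cite{BG}, an \emph{$\FF$-fBm} is a process
\[
W^H_t=\int_0^tK_H(t,r)\,dB_r,
\]
where $B$ is an $\FF$-Brownian motion in $\R^d$ and $K_H$ is the standard Volterra kernel \cite[Section~5.1]{Nu}. It is normalized so that each coordinate of $W^H_t-W^H_s$ has variance $|t-s|^{2H}$.

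\begin{definition}
A \emph{local solution} of \eqref{sde} consists of an $\FF$-fBm $W^H$, a continuous adapted process $X$ and a stopping time $\zeta$ with values in $(0,1]$, such that almost surely, for all $t\in[0,1]$,
\[
A_t:=\int_0^{t\wedge\zeta}|b_r(X_r)|\,dr<\infty,\qquad X_t=x+\int_0^{t\wedge\zeta}b_r(X_r)\,dr+W^H_t.
\]
It is a \emph{weak solution} if $\zeta\equiv1$. It is \emph{subcritical} if $A\in\C^{H+}$ almost surely.
\end{definition}

The H\"older exponent and constant of $A$ may be random, and no moments are required. Our first result decides when a subcritical solution exists.

\begin{theorem}[Criterion for existence]\label{th:ex}
Let $d\in\N$, $H\in(0,1)$, $x\in\R^d$, and let $b\colon[0,1]\times\R^d\to\R^d$ be Borel. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] Equation \eqref{sde} has a subcritical local solution.
\item[\rm(ii)] Almost surely there is $t_0>0$ such that $t\mapsto\int_0^{t\wedge t_0}|b_r(x+W^H_r)|\,dr$ belongs to $\C^{H+}$.
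\end{enumerate}
\end{theorem}

\begin{theorem}[Uniqueness in law]\label{th:un}
Let $d\in\N$, $H\in(0,1)$, $x\in\R^d$, and let $b$ be Borel.
\begin{enumerate}
\item[\rm(i)] For any two subcritical local solutions of \eqref{sde}, the laws of $(X,\zeta)$ and $(X',\zeta')$ have a coupling under which $X=X'$ on $[0,\zeta\wedge\zeta']$. In particular, all subcritical weak solutions have the same law.
\item[\rm(ii)] If $d=1$, then subcritical weak solutions are pathwise unique.
\end{enumerate}
\end{theorem}

The exponent $H$ cannot be lowered. Take $d=1$, $x=0$ and $b_t(y)=\gamma t^{\gamma-1}\operatorname{sign}y$ with $0<\gamma<H$; compare \cite[Section~1.3]{GG}. Then both $t^\gamma+W^H_t$ and $-t^\gamma+W^H_t$ solve \eqref{sde} for a positive time, and $A_t=t^\gamma$ during this time.

\begin{remark}\label{r:LPS}
If $b$ is bounded, then every weak solution is subcritical. The same holds if $b\in L_qL_p$ with $p,q\in[1,\infty)$ satisfying \eqref{LPS}. Indeed, put $\gamma:=1-1/q-Hd/p>H$. By \cite[Corollary~3.13]{BG}, if $m\ge2$ and $\psi$ is adapted with total variation in $L_m(\Omega)$, then
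\[
\Bigl\|\int_s^t|b_r(\psi_r+W^H_r)|\,dr\Bigr\|_{L_m(\Omega)}\le C\|b\|_{L_qL_p}(t-s)^\gamma(1+y^{1-1/q}),\qquad
y:=\frac{\|[\psi]_{1\text{-var};[s,t]}\|_{L_m(\Omega)}}{(t-s)^H}.
\]
Apply this to $\psi=X-W^H$ stopped when $A$ reaches $n$. It bounds $y$ uniformly in $n,s,t$, and hence $\|A_t-A_s\|_{L_m(\Omega)}=O((t-s)^\gamma)$. Kolmogorov's criterion gives $A\in\C^{H+}$. So in both cases Theorem~\ref{th:un} gives uniqueness in law among all weak solutions.
\end{remark}

Condition (ii) of Theorem~\ref{th:ex} involves only the noise, and it can be checked for drifts that are far from subcritical in the sense of \eqref{LPS}.

\begin{theorem}[Existence from almost every point]\label{th:ae}
Let $d\in\N$, $H\in(0,1)$, and let $p,q\in[1,\infty)$ satisfy \eqref{ae}. If $b\in L_qL_p$, then \eqref{sde} has a subcritical local solution for Lebesgue almost every $x$.
\end{theorem}

\begin{theorem}[Non-existence from every point]\label{th:no}
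Let $d\in\N$, $H\in(0,1)$, and let $p,q\in[1,\infty)$ satisfy
\begin{equation}\label{nosol}
\frac{1-H}{q}+\frac{Hd}{p}>1-H\qquad\text{and}\qquad\max\Bigl(\frac1q,\ \frac{1-\kappa}{q}+\frac{\kappa}{p}\Bigr)>1-H.
\end{equation}
Then there is $b\in L_qL_p$ such that for every $x\in\R^d$ equation \eqref{sde} has no local solution, subcritical or not. This drift is bounded and Lipschitz in space on $[\eps,1]\times\R^d$ for every $\eps>0$.
\end{theorem}

For example, let $p=q$. Condition \eqref{BG} reads $p>\frac{1+H(d-1)}{1-H}$, whereas the threshold for local solvability from almost every point is $p=\frac1{1-H}$ in every dimension. For $H=1/2$ and $p,q\ge2$, local existence from almost every point also follows from Girsanov's theorem. We do not know of an earlier version of Theorem~\ref{th:no} for any $H$. Note that Theorems~\ref{th:ex} and~\ref{th:ae} are local in time, and that we do not treat the boundary cases between \eqref{ae} and \eqref{nosol}.

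The proofs go as follows. Lemma~\ref{l:loc} shows that, given a subcritical solution and a small $h$, there is a deterministic set on which $b$ satisfies a subcritical Morrey bound at time scales below $h$. Outside this set the solution accumulates drift at most $h^\alpha$, for some $\alpha>H$. For uniqueness, we show that discarding this part of the drift changes the law on a grid of mesh $h$ by about $h^{\alpha-H}$ in total variation. For existence, we add up the discarded parts over all scales into a single potential $V$. Subcriticality then reduces to the finiteness of $\int V_r(X_r)\,dr$, and Lemma~\ref{l:FK} transfers this property between $X$ and $x+W^H$.

\section{Proof of the main results}\label{s:proofs}

We write $W:=W^H$ and $\E^s:=\E(\cdot\,|\,\F_s)$. The length of an interval $J$ is $|J|$, and $\BB(y,r)$ is the ball with centre $y$ and radius $r$. Functions on $[0,1]\times\R^d$ are extended by zero to other times.

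Given $\F_s$, the vector $W_t-\E^sW_t$ is centred Gaussian with covariance $\sigma_{s,t}^2I_d$. We denote its density by $\varphi_{s,t}$. For $s\le t,t'$,
\begin{equation}\label{sig}
c(t-s)^H\le\sigma_{s,t}\le(t-s)^H,\qquad|\sigma_{s,t}-\sigma_{s,t'}|\le|t-t'|^H.
\end{equation}
The lower bound follows from $K_H(t,r)\ge c(t-r)^{H-1/2}$ \cite[Proposition~A.1]{BG}. The other two bounds hold because $\mathrm{Id}-\E^s$ is an orthogonal projection.

Fix a smooth $\chi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $J=[u,u']\subset[0,1]$ put $\chi_J(t):=\chi((t-u)/|J|)$. By Proposition~\ref{p:CM}, $\chi_J=\int_0^\cdot K_H(\cdot,r)v_J(r)\,dr$, where $v_J=0$ on $[0,u]$ and $\|v_J\|_{L_2}\le C|J|^{-H}$. The Gaussian vector $\xi_J:=\int_0^1v_J\,dB$ is independent of $\F_u$.

For $z\in\R^d$, the shift $B\mapsto B+z\int_0^\cdot v_J$ sends $W$ to $W+z\chi_J$. Let $r\le u$, let $G$ be a functional of $B$ and of $\F_r$-measurable variables, and let $G^z$ be its value after the shift. The Cameron--Martin theorem gives
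\begin{equation}\label{CM}
\E^rG^z=\E^r\bigl[G\exp\bigl(z\cdot\xi_J-\tfrac12|z|^2\|v_J\|_{L_2}^2\bigr)\bigr],\qquad\E^r\bigl[\nabla_zG^z|_{z=0}\bigr]=\E^r[G\xi_J].
\end{equation}
We use the second identity only when $G$ is a bounded functional with bounded continuous derivative, multiplied by a polynomial in Wiener integrals. By Kolmogorov's criterion and a union bound, for every small $\eps>0$,
\begin{equation}\label{Xi}
|W_t-W_s|\le\Xi|t-s|^{H-\eps}\ \text{ for all }s,t,\qquad|\xi_J|\le\Xi|J|^{-H-\eps}\ \text{ for all dyadic }J.
\end{equation}

\subsection{Proof of Theorem~\ref{th:no}: no solution from any point}

We first build a deterministic trap which has a small norm, but catches a nearby solution and carries it a unit distance.

\begin{lemma}\label{l:trap}
Let $a\in(0,1)$ satisfy $\frac{1-a}q+\frac{ad}p>1-a$, and put $\nu:=1-\frac1a+\frac dp+\frac1{aq}$. For every $\ell\in(0,1/3)$ there are points $o_t\in\R^d$ and a bounded field $g\colon[0,\ell^{1/a}]\times\R^d\to\R^d$, uniformly Lipschitz in space, with the following properties.
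\begin{enumerate}
\item[\rm(a)] $g_t$ is supported in $\BB(o_t,4\ell)$, and $\|g\|_{L_qL_p}\le C\ell^\nu$.
\item[\rm(b)] Let $|\omega_0|\le2\ell$ and $|\omega_t-\omega_s|\le|t-s|^a$ for all $s,t$. Then for the solution of $y=\omega+\int_0^\cdot g_t(y_t)\,dt$ there is $t_*$ such that $|y_{t_*}-y_0|\ge1$ and $y_t\in\BB(o_t,3\ell)$ for $t\le t_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf n$ be a smooth vector field supported in $\BB(0,4)$ with $\mathsf n(y)=y/|y|$ for $1/4\le|y|\le3$. A \emph{stage} of radius $r$ and centre $o$ is the field $-\lambda\mathsf n((y-o)/r)$ applied for a time $\Delta:=(r/4)^{1/a}$, where $\lambda:=4r/\Delta$.

Suppose that a stage with centre $0$ starts at time $s$, and that $|y_s|\le2r$. Put $z_t:=y_t-\omega_t+\omega_s$, so that $|y-z|\le r/4$ during the stage. When $r/2\le|z|\le5r/2$, we have $r/4\le|y|\le3r$, and the angle between $y$ and $z$ is at most $\pi/6$. Then $\frac d{dt}|z|\le-\lambda/2$. Hence $|z_t|\le\max(r/2,\,2r-\lambda(t-s)/2)$. So $y$ stays within $3r$ of the centre and ends within $r$ of it.

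Take $r_*=2^{-m}\ell$. Apply stages of radii $\ell,\ell/2,\dots,r_*$ with centre $0$. Then apply $\lceil2/r_*\rceil$ stages of radius $r_*$, moving the centre by $r_*e_1$ before each one, and put $g=0$ afterwards. The solution follows the centre and moves by at least $2-3\ell\ge1$. The total duration is at most $\frac12\ell^{1/a}+Cr_*^{1/a-1}$. A stage of radius $r$ contributes $Cr^{q\nu}$ to $\|g\|_{L_qL_p}^q$, and the assumption on $a$ says that $q\nu>1$. Thus $\|g\|^q_{L_qL_p}\le C(\ell^{q\nu}+r_*^{q\nu-1})$. It remains to take $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:no}]
Choose $a<H$ such that \eqref{nosol} holds with $H$ replaced by $a$, also in the definition of $\kappa$. The second inequality then says that $\nu-\mu/q-(d-\mu)/p$ is positive at $\mu=0$ or at $\mu=\min(d,1/a)$. So we can fix $0<\mu'<\mu<\min(d,1/a)$ with
\[
\nu':=\nu-\mu/q-(d-\mu')/p>0.
\]

For $n\in\N$ put $J_n:=[2^{-n},\frac322^{-n}]$ and $I_n:=[\frac322^{-n},2^{1-n}]$. Let $\ell$ be small, so that $L:=\ell^{1-\mu'/d}\in(8\ell,1)$ and $I_n$ contains $\lceil\ell^{-\mu}\rceil$ disjoint time slots of length $\ell^{1/a}$. Let $U_1,U_2,\dots$ be uniform on $[0,L)^d$, independent of each other and of $W$. In the $j$th slot place a copy of the trap at each point of $(U_j+L\Z^d)\cap\BB(0,n+2)$. The copies have disjoint supports at each time, so their sum $b^n$ satisfies
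\[
\|b^n\|_{L_qL_p}\le C_n\ell^{\nu}\ell^{-\mu/q}L^{-d/p}=C_n\ell^{\nu'}.
\]

Let $\mathcal S_n$ be the set of continuous paths $\omega$ on $I_n$ for which the solution of $y=\omega+\int_{\min I_n}^\cdot b^n_t(y_t)\,dt$ starts in $\BB(0,n)$ and has oscillation less than $1$. Fix $\omega$ with $|\omega_t-\omega_s|\le|t-s|^a$ whenever $|t-s|\le\ell^{1/a}$. The position of $y$ at the start of slot $j$ is a function of $U_1,\dots,U_{j-1}$. If it lies in $\BB(0,n+1)$, then with conditional probability at least $c(\ell/L)^d=c\ell^{\mu'}$ it is within $2\ell$ of the centre of a trap. In that case $\omega\notin\mathcal S_n$ by Lemma~\ref{l:trap}. Hence $\omega\in\mathcal S_n$ with probability at most $\exp(-c\ell^{\mu'-\mu})$.

The path $W$ satisfies the above increment bound with probability tending to $1$ as $\ell\to0$. By Fubini's theorem we can therefore fix $\ell$ and the values of the $U_j$ so that
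\[
\|b^n\|_{L_qL_p}\le2^{-n},\qquad\P(W|_{I_n}\in\mathcal S_n)\le4^{-n}\exp(-n^2\|v_{J_n}\|_{L_2}^2).
\]

Put $b:=\sum_nb^n$. Suppose that $(X,W,\zeta)$ is a local solution, and let $z_n:=(X-W)_{2^{-n}}$. Since $z_n$ is $\F_{2^{-n}}$-measurable and $\chi_{J_n}=1$ on $I_n$, \eqref{CM} and the Cauchy--Schwarz inequality give
\[
\P\bigl(|z_n|\le n,\ z_n+W|_{I_n}\in\mathcal S_n\bigr)\le2^{-n}.
\]
On the other hand, $b=0$ in the interior of $J_n$. So if $\zeta\ge2^{1-n}$, then $X|_{I_n}$ is the solution driven by $z_n+W|_{I_n}$. Since $\zeta>0$ and $X$ is continuous at $0$, the event in the last display occurs for all large $n$. This contradicts the Borel--Cantelli lemma.
\end{proof}

\subsection{Density and integral bounds}

Let $\gamma\in(H,1)$ and $M\ge1$. A process $\psi$ on $[s,1]$ is called \emph{$(\gamma,M)$-admissible} if it is adapted, absolutely continuous, and almost surely
\[
\int_J|\dot\psi_r|\,dr\le M|J|^\gamma\qquad\text{for all intervals }J\subset[s,1].
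\]
The initial value $\psi_s$ can be any $\F_s$-measurable vector. Until the end of Section~\ref{s:FK}, $\psi$ is such a process, $X:=\psi+W$, and $\delta:=(\gamma-H)/2$.

For bounded Borel $g\colon\R^d\to\R$ and $s\le u<t$ we have
\begin{equation}\label{duh}
\E^ug(X_t)=(g*\varphi_{u,t})(\psi_u+\E^uW_t)+\E^u\int_u^t(g*\nabla\varphi_{r,t})(\psi_r+\E^rW_t)\cdot\dot\psi_r\,dr.
\end{equation}
For smooth $g$, differentiate $r\mapsto g(\psi_r+W_t)$ and condition on $\F_r$. The general case follows by a monotone class argument, because $|g*\nabla\varphi_{r,t}|\le C\|g\|_\infty(t-r)^{-H}$ and Lemma~\ref{l:el} applies.

\begin{lemma}\label{l:dens}
For every $N\ge1$ there is $h_0>0$ such that the following holds for $0<t-s\le h_0$ and Borel $g\ge0$. With $\eta:=(t-s)^N\|g\|_{L_1(\R^d)}$,
\[
\E^sg(X_t)\le2\E^sg(\psi_s+W_t)+\eta,\qquad\E^sg(\psi_s+W_t)\le2\E^sg(X_t)+\eta.
\]
In particular, if $\psi$ is admissible on $[0,1]$, then $X_t$ has a density bounded by $Ct^{-Hd}$.
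\end{lemma}

\begin{proof}
We may assume that $g$ is bounded and integrable and, after increasing $\eta$ slightly, that $\eta>0$. Considering the cases $|y|\le(t-r)^{H-\delta}$ and $|y|>(t-r)^{H-\delta}$ separately, we get from \eqref{sig}
\[
|\nabla\varphi_{r,t}(y)|\le C(t-r)^{-H-\delta}\bigl(\varphi_{r,t}(y)+(t-r)^N\bigr).
\]
For $u\in[s,t]$ put $P_u:=\E^ug(\psi_u+W_t)+\eta$ and $Q_u:=\E^ug(X_t)+\eta$. Then \eqref{duh} gives
\[
|Q_u-P_u|\le\E^u\int_u^tP_r\lambda_r\,dr,\qquad\lambda_r:=C(t-r)^{-H-\delta}|\dot\psi_r|.
\]
By Lemma~\ref{l:el}, $\int_s^t\lambda_r\,dr\le C(t-s)^\delta\le1/4$ if $h_0$ is small. The number $R:=\sup_u\|P_u/Q_u\|_{L_\infty(\Omega)}$ is finite. Since $Q$ is a martingale and $\lambda$ is adapted,
\[
|Q_u-P_u|\le R\,\E^u\Bigl[Q_t\int_u^t\lambda_r\,dr\Bigr]\le\frac R4Q_u.
\]
Thus $R\le1+R/4$, and so $|Q_s-P_s|\le Q_s/3$. This implies both inequalities. For the density bound take $s=\max(t-h_0,0)$.
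\end{proof}

For $\alpha\in(H,1)$, $h\in(0,1]$ and a Borel function $g$ on $\R\times\R^d$, introduce the Morrey norm at time scales below $h$:
\[
\|g\|_{\alpha,h}:=\sup_{|J|\le h,\ y\in\R^d}|J|^{-\alpha-Hd}\int_J\int_{\BB(y,|J|^H)}|g_r(z)|\,dz\,dr.
\]

\begin{lemma}\label{l:kry}
Let $H<\alpha'<\alpha<1$ and $m\ge1$. The random variable
\[
\Lambda:=\sup_{J\subset[s,1],\ |J|\le h}|J|^{-\alpha'}\int_J|g_r(X_r)|\,dr
\]
satisfies $\E^s\Lambda^m\le\|g\|_{\alpha,h}^m\,\E^s\Xi$, where $\Xi$ does not depend on $g$, $h$, $s$ or $\psi$.
\end{lemma}

\begin{proof}
We may assume that $g\ge0$ is bounded, $\|g\|_{\alpha,h}\le1$, and $m$ is large. Take $\eps>0$ with $\alpha_1:=\alpha-d\eps>\alpha'$. We claim that for $0<t-u\le h$, $j\in\{0,1\}$ and $\F_u$-measurable $z$,
\begin{equation}\label{free}
\int_u^t(g_r*|\nabla^j\varphi_{u,r}|)(z+\E^uW_r)\,dr\le(t-u)^{\alpha_1-jH}\,\E^u\Xi.
\end{equation}
Indeed, for $r-u\in[l/2,l]$ we have $|\nabla^j\varphi_{u,r}(y)|\le Cl^{-jH-Hd}\exp(-c|y|^2l^{-2H})$. By \eqref{Xi}, the point $\E^uW_r$ lies within $Rl^H$ of $W_u$, where $R:=l^{-\eps}\E^u\Xi\ge1$. Cover $\R^d$ by a grid of cubes of diameter $l^H$ and use the Morrey bound on each cube. These values of $r$ then contribute at most $CR^dl^{\alpha-jH}$. Summing over $l=2^{-k}(t-u)$ and using Jensen's inequality, we get \eqref{free}.

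Now apply \eqref{duh} to $g_r(X_r)$, integrate in $r$, and use \eqref{free} in both terms. This gives
\[
\E^u\int_u^tg_r(X_r)\,dr\le(t-u)^{\alpha_1}\E^u\Xi+(t-u)^{\alpha_1-H}\E^u\Bigl[\Xi\int_u^t|\dot\psi_r|\,dr\Bigr]\le(t-u)^{\alpha_1}\E^u\Xi.
\]
By Lemma~\ref{l:gar}, $\E^s(\int_Jg_r(X_r)\,dr)^m\le|J|^{m\alpha_1}\E^s\Xi$ for all $J\subset[s,1]$ with $|J|\le h$. Every such interval is covered by two intervals of comparable length from one of the grids $s+2^{-k}h\Z$, $k\ge0$. Summing over the grid intervals, we obtain
\[
\E^s\Lambda^m\le\sum_{k\ge0}(2^{-k}h)^{m(\alpha_1-\alpha')-1}\,\E^s\Xi.
\]
The series is bounded uniformly in $h$ once $m(\alpha_1-\alpha')>1$.
\end{proof}

\subsection{Main localization bound}

Lemma~\ref{l:kry} says that a Morrey function has a H\"older integral along $X$. We now prove an approximate converse.

\begin{lemma}\label{l:loc}
Let $\psi$ be $(\gamma,M)$-admissible on $[0,1]$ with $\psi_0=x$. Let $\tau\le1$ be a stopping time, and let $f\ge0$ be a Borel function such that almost surely
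\begin{equation}\label{path}
\int_{J\cap[0,\tau]}f_r(X_r)\,dr\le M|J|^\gamma\qquad\text{for all intervals }J.
\end{equation}
Let $\alpha\in(H,\gamma)$. Then for all sufficiently small $h=2^{-k}$ there is a Borel set $G\subset[h,1]\times\BB(x,1/h)$ such that
\[
\|f\1_G\|_{\alpha,h}\le1,\qquad\E\int_0^\tau(f\1_{G^c})_r(X_r)\,dr\le h^\alpha.
\]
\end{lemma}

\begin{proof}
Fix $\eps>0$ with $\gamma-(d+2)\eps>\alpha$, and $N$ with $(1-\eps)N\ge d+2$. Put
\[
\eps':=\eps H/3,\qquad l:=h^{1-\eps},\qquad\eta:=(2l)^N.
\]
Consider the intervals $I=[jh,(j+1)h)\subset[l,1]$. For $t\in I$ let $s=s(t):=jh-l$, so that $l\le t-s\le2l$. On the strips $I\times\R^d$ define Borel functions $\rho^-\le\rho^+$ and $w$ by
\begin{gather*}
\rho^-_t(y)\,dy=\P(X_t\in dy,\ t<\tau),\qquad\rho^+_t(y)\,dy=\P(X_t\in dy,\ s<\tau),\\
w_t(y):=\eta+\E\bigl[\1_{s<\tau}\,\varphi_{s,t}(y-\psi_s-\E^sW_t)\bigr].
\end{gather*}
Since $\{s<\tau\}\in\F_s$, Lemma~\ref{l:dens} shows that for every $t$ and almost every $y$,
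\begin{equation}\label{rw}
\rho^+\le2w,\qquad w\le2\rho^++2\eta.
\end{equation}

\textbf{Step 1: $w$ varies slowly.} We claim that
\begin{equation}\label{har}
w_t(y)\le Cw_{t'}(y')\qquad\text{if }t,t'\in I\text{ and }|y-y'|\le h^{H-\eps'}.
\end{equation}
Put $z:=y-\psi_s-\E^sW_t$ and $z':=y'-\psi_s-\E^sW_{t'}$. The event $|\E^s(W_t-W_{t'})|>h^{H-\eps'}$ has probability at most $C\exp(-ch^{-2\eps'})$, so it contributes at most $C\eta$ to $w_t(y)$. On the event $|z|>l^Hh^{-\eps'}$ we have $\varphi_{s,t}(z)\le C\eta$. Outside these two events, \eqref{sig} and the identity $h^H=l^Hh^{3\eps'}$ give
\[
|z|\le l^Hh^{-\eps'},\qquad|z-z'|\le2l^Hh^{2\eps'},\qquad|\sigma_{s,t}-\sigma_{s,t'}|\le l^Hh^{3\eps'}.
\]
Both $\sigma_{s,t}$ and $\sigma_{s,t'}$ are comparable to $l^H$. Hence $|z|^2/\sigma_{s,t}^2$ and $|z'|^2/\sigma_{s,t'}^2$ differ by at most $Ch^{\eps'}$, and $\varphi_{s,t}(z)\le C\varphi_{s,t'}(z')$. As $w\ge\eta$, this proves \eqref{har}.

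\textbf{Step 2: a Morrey bound.} Put $g:=f\rho^-/w$ on the strips and $g:=0$ elsewhere. Let $|J|\le h$, $t\in J\cap I$ and $y\in\R^d$. By \eqref{path},
\[
\int_{J\cap I}\int_{\BB(y,|J|^H)}f\rho^-\le M|J|^\gamma\,\P\bigl(s<\tau,\ X_r\in\BB(y,|J|^H)\text{ for some }r\in J\cap I\bigr).
\]
By \eqref{Xi}, the oscillation of $X$ on $J\cap I$ exceeds $\frac12|J|^{H-\eps'}$ with probability at most $C|J|^{N+Hd}\le C\eta|J|^{Hd}$. So, for small $h$, the probability in the last display is at most
\[
\int_{\BB(y,|J|^{H-\eps'})}\rho^+_t+C\eta|J|^{Hd}\le C|J|^{Hd-d\eps}w_t(y),
\]
where we used \eqref{rw} and \eqref{har}. By \eqref{har} again, $w\ge cw_t(y)$ on $(J\cap I)\times\BB(y,|J|^H)$. Since $J$ meets at most two of the intervals $I$, we get
\begin{equation}\label{gM}
\|g\|_{\gamma-d\eps,h}\le C.
\end{equation}

Let $G$ be the set of points $(t,y)$ of the strips with $y\in\BB(x,1/h)$ and $\rho^-_t(y)\ge w_t(y)/8$. Then $f\1_G\le8g$. Hence $\|f\1_G\|_{\alpha,h}\le Ch^{\gamma-d\eps-\alpha}\le1$ for small $h$.

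\textbf{Step 3: the complement of $G$.} We have to bound $\int_{G^c}f\rho^-$. We split $G^c$ into four parts.

The times outside the strips lie in $[0,2l]\cup\{1\}$. By \eqref{path}, they contribute at most $M(2l)^\gamma\le Ch^{\gamma-\eps}$.

The region $|y-x|\ge1/h$ contributes at most $M\,\P(\sup_t|X_t-x|\ge1/h)\le Ch$.

Where $|y-x|<1/h$ and $w\le4\eta$, we have $f\rho^-\le4\eta g$. By \eqref{gM}, this part contributes at most $C\eta h^{-d-1}\le Ch$.

On the rest of $G^c$ we have $w>4\eta$ and $\rho^-<w/8$. There \eqref{rw} gives $\rho^+\ge w/4$, and so $f\rho^-=gw\le8g(\rho^+-\rho^-)$. Moreover,
\[
\int g(\rho^+-\rho^-)=\E\int g_t(X_t)\1_{s(t)<\tau\le t}\,dt\le\E\int_\tau^{(\tau+2l)\wedge1}g_t(X_t)\,dt.
\]
The last interval is a union of at most $3h^{-\eps}$ intervals of length at most $h$. By \eqref{gM} and Lemma~\ref{l:kry} with $\alpha'=\gamma-(d+1)\eps$, the right-hand side is at most $Ch^{\gamma-(d+2)\eps}$.

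All four contributions are $o(h^\alpha)$, which proves the lemma.
\end{proof}

Adding up the discarded parts over all scales, we reduce the H\"older property of $\int f$ to the finiteness of one integral.

\begin{corollary}\label{c:V}
In the setting of Lemma~\ref{l:loc}, there are $k_0\in\N$, bounded Borel sets $G_k\subset[2^{-k},1]\times\R^d$ and a Borel function $V$ with values in $[0,\infty]$, such that for $k\ge k_0$
\begin{equation}\label{V1}
\E\int_0^\tau V_r(X_r)\,dr<\infty,\qquad\int_{G_k}f<\infty,\qquad f\1_{G_k^c}\le2^{-k\alpha}V.
\end{equation}
Furthermore, let $Y$ be the sum of an fBm and a $(\gamma',M')$-admissible process on $[0,1]$, on any filtered probability space. Then there is a random variable $L\ge0$ such that
\begin{equation}\label{V2}
\int_Jf_r(Y_r)\,dr\le2|J|^\alpha\Bigl(L+\int_JV_r(Y_r)\,dr\Bigr)\qquad\text{whenever }|J|\le2^{-k_0},
\end{equation}
and $\E L$ is bounded by a constant which depends on $Y$ only through $\gamma'$ and $M'$.
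\end{corollary}

\begin{proof}
Fix $\alpha<\alpha'<\alpha''<\gamma$. Let $G_k$ be the set from Lemma~\ref{l:loc} with $h=2^{-k}$ and exponent $\alpha''$. Then $V:=\sum_{k\ge k_0}2^{k\alpha}f\1_{G_k^c}$ satisfies \eqref{V1}. Let $\Lambda_k$ be the variable of Lemma~\ref{l:kry} for the process $Y$, the function $f\1_{G_k}$, the scale $2^{-k}$ and the exponent $\alpha'$. Put $L:=\sum_{k\ge k_0}2^{-k(\alpha'-\alpha)}\Lambda_k$. If $2^{-k-1}<|J|\le2^{-k}$, then \eqref{V2} follows from $f\le f\1_{G_k}+2^{-k\alpha}V$.
\end{proof}

\subsection{Comparison of Feynman--Kac functionals}\label{s:FK}

The laws of $X$ and $x+W$ may be mutually singular on every time interval. Nevertheless, over a short time, killing by a potential affects them in almost the same way. The reason is that a path is killed only once, so the errors made on disjoint intervals can be summed.

\begin{lemma}\label{l:FK}
Let $\psi$ be $(\gamma,M)$-admissible on $[0,1]$ with $\psi_0=x$. For all $T\in(0,1]$ and all Borel $V\colon[0,1]\times\R^d\to[0,\infty]$,
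\[
\Bigl|\E\exp\Bigl(-\int_0^TV_r(X_r)\,dr\Bigr)-\E\exp\Bigl(-\int_0^TV_r(x+W_r)\,dr\Bigr)\Bigr|\le CT^\delta,
\]
where $C$ does not depend on $V$.
\end{lemma}

\begin{proof}
Both $X_r$ and $x+W_r$ have densities. By truncation and mollification we may therefore assume that $V$ is smooth and compactly supported. For $0\le r\le t\le T$ put
\begin{gather*}
F_{r,t}(z):=\exp\Bigl(-\int_r^tV_u(z+W_u)\,du\Bigr),\qquad F^X_{r,t}:=\exp\Bigl(-\int_r^tV_u(X_u)\,du\Bigr),\\
P_{r,t}:=1-\E^rF_{r,t}(\psi_r),\qquad Q_{r,t}:=1-\E^rF^X_{r,t}.
\end{gather*}
Let $l_k:=2^{-k}T$ and $r_k:=(r+l_k)\wedge T$, and define
\[
\Gamma_r:=\sum_{k\ge0}l_k^{-H-\delta}(P_{r,r_k}+l_k).
\]
This process is bounded, since $P_{r,r_k}\le\|V\|_\infty l_k$ and $H+\delta<1$.

\textbf{Step 1: a gradient bound.} We claim that $|\E^r\nabla F_{r,t}(\psi_r)|\le C\Gamma_r$ for $r<t\le T$. Choose $n$ with $l_{n+1}<t-r\le l_n$. For $k\ge n$ let $J_k:=[r+l_{k+2},r+l_{k+1}]\subset[r,t]$. Put $\phi_n:=\chi_{J_n}$ and $\phi_k:=\chi_{J_k}-\chi_{J_{k-1}}$ for $k>n$. The partial sums of $\sum_k\phi_k$ converge boundedly to $\1_{(r,\infty)}$. So $\nabla F_{r,t}$ is the sum over $k$ of the derivatives of $F_{r,t}$ under shifts of $W$ in the direction $\phi_k$.

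For $k>n$, the function $\phi_k$ vanishes after $r_k$, and $r_k<t$. Hence the $k$th derivative does not change if we replace $F_{r,t}$ by $F_{r,t}-F_{r_k,t}$. For $k=n$ we replace $F_{r,t}$ by $F_{r,t}-1$, and note that $t\le r_n$. In both cases the new functional is bounded in absolute value by $1-F_{r,r_k}$. By \eqref{CM}, the conditional expectation of the $k$th derivative has norm at most
\[
\E^r\bigl[(1-F_{r,r_k}(\psi_r))|\xi_k|\bigr].
\]
Here $\xi_k$ is centred Gaussian, independent of $\F_r$, and has variance at most $Cl_k^{-2H}$. Splitting according to whether $|\xi_k|\le l_k^{-H-\delta}$, we bound this by $Cl_k^{-H-\delta}(P_{r,r_k}+l_k)$. The claim follows.

\textbf{Step 2: summing the errors.} The derivative of $u\mapsto F^X_{r,u}F_{u,t}(\psi_u)$ equals $F^X_{r,u}\nabla F_{u,t}(\psi_u)\cdot\dot\psi_u$. Hence Step 1 gives
\begin{equation}\label{PQ}
|P_{r,t}-Q_{r,t}|\le C\,\E^r\int_r^tF^X_{r,u}\Gamma_u|\dot\psi_u|\,du.
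\end{equation}
Define a finite number $D$ and a random measure $\mu$ on $[0,T]$ by
\[
D:=\E\int_0^TF^X_{0,r}\Gamma_r|\dot\psi_r|\,dr,\qquad\mu(du):=F^X_{0,u}\bigl(V_u(X_u)+\Gamma_u|\dot\psi_u|\bigr)\,du.
\]
Then $\E\mu([0,T])\le1+D$. We have $F^X_{0,r}Q_{r,t}=\E^r\int_r^tF^X_{0,u}V_u(X_u)\,du$, so \eqref{PQ} implies $F^X_{0,r}P_{r,r_k}\le C\,\E^r\mu([r,r_k])$. By Fubini's theorem and admissibility,
\[
\int_0^T\mu([r,r_k])|\dot\psi_r|\,dr\le Ml_k^\gamma\,\mu([0,T]).
\]
Inserting these bounds into the definition of $D$, we obtain
\[
D\le C\sum_{k\ge0}l_k^{\gamma-H-\delta}(1+D)\le CT^\delta(1+D).
\]
So $D\le CT^\delta$ if $T$ is below a constant independent of $V$. For such $T$ the lemma is \eqref{PQ} with $r=0$ and $t=T$. For larger $T$ it is trivial.
\end{proof}

\subsection{Proofs of weak existence}

For a local solution and $\gamma\in(H,1)$, $M\ge1$, define the stopping time
\begin{equation}\label{tau}
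\tau:=\zeta\wedge\inf\Bigl\{t\colon\int_J|b_r(X_r)|\,dr>M|J|^\gamma\text{ for some interval }J\subset[0,t]\Bigr\}.
\end{equation}
The process $\psi:=(X-W)_{\cdot\wedge\tau}$ is $(\gamma,M)$-admissible, $\psi+W=X$ on $[0,\tau]$, and \eqref{path} holds with $f=|b|$. If the solution is subcritical, then $\P(\tau=\zeta)\to1$ as $\gamma\downarrow H$ and $M\to\infty$.

\begin{proof}[Proof of Theorem~\ref{th:ex}]
(i)$\Rightarrow$(ii). Fix $\gamma$, $M$ and $\alpha\in(H,\gamma)$. Apply Corollary~\ref{c:V} to the above $\tau$, $\psi$ and $f=|b|$. On $\{\tau\ge T\}$ we have $\int_0^TV_r(\psi_r+W_r)\,dr<\infty$ almost surely. Applying Lemma~\ref{l:FK} to $\lambda V$ and letting $\lambda\downarrow0$, we get
\[
\P\Bigl(\int_0^TV_r(x+W_r)\,dr<\infty\Bigr)\ge\P(\tau\ge T)-CT^\delta.
\]
Use \eqref{V2} with $Y=x+W$ and let $T\to0$. It follows that the event in (ii) has probability at least $\P(\tau>0)\ge\P(\tau=\zeta)$. This can be made arbitrarily close to $1$.

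(ii)$\Rightarrow$(i). \textbf{Step 1: setup.} By Blumenthal's zero--one law for $B$, condition (ii) holds with a deterministic H\"older exponent. Take $\gamma>H$ below this exponent. Define $\tau$ by \eqref{tau} with $X=x+W$, $\zeta=1$ and $M=1$. Then $\tau>0$ almost surely, and \eqref{path} holds with $f=|b|$ by monotone convergence. Fix $H<a<\alpha<\gamma$, and take $V$ and $G_k$ from Corollary~\ref{c:V} with $\psi\equiv x$. By \eqref{V1},
\begin{equation}\label{small}
\lim_{T\to0}\E\exp\Bigl(-\int_0^TV_r(x+W_r)\,dr\Bigr)=1.
\end{equation}

Put $b^n_t(y):=b_t(y)\1_{|b_t(y)|\le n,\ |y|\le n}$. This function belongs to every $L_qL_p$. By \cite[Theorem~2.1]{BG}, the equation with drift $b^n$ has a weak solution, with noise $W^n$ and underlying Brownian motion $B^n$. The $\C^a([0,t])$-seminorm of the integral of $|b^n|$ along this solution is continuous in $t$, because $b^n$ is bounded. Let $\vartheta^n$ be the first time at which it equals $1$, with $\vartheta^n:=1$ if there is no such time. Let $Y^n$ be the solution with the drift switched off at $\vartheta^n$. Then $Y^n-W^n$ is $(a,1)$-admissible.

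\textbf{Step 2: a uniform lifetime.} By Lemma~\ref{l:FK} and \eqref{small},
\[
\lim_{T\to0}\sup_n\P\Bigl(\int_0^TV_r(Y^n_r)\,dr>1\Bigr)=0.
\]
On $\{\vartheta^n<T\}$ with $T\le2^{-k_0}$, inequality \eqref{V2} gives
\[
1\le2T^{\alpha-a}\Bigl(L^n+\int_0^TV_r(Y^n_r)\,dr\Bigr),\qquad\text{where }\sup_n\E L^n<\infty.
\]
Hence $\zeta^n:=\vartheta^n\wedge\inf\{t\colon\int_0^tV_r(Y^n_r)\,dr>1\}$ satisfies
\begin{equation}\label{life}
\lim_{T\to0}\sup_n\P(\zeta^n<T)=0.
\end{equation}
Put $\psi^n:=(Y^n-W^n)_{\cdot\wedge\zeta^n}$, $X^n:=\psi^n+W^n$ and $A^n:=\int_0^{\cdot\wedge\zeta^n}|b^n_r(X^n_r)|\,dr$. Note that $\int_0^{\zeta^n}V_r(X^n_r)\,dr\le1$.

\textbf{Step 3: convergence.} The processes $\psi^n$ and $A^n$ have $\C^a$-seminorm at most $1$, so the laws of $(\psi^n,A^n,\zeta^n,B^n,W^n)$ are tight. After passing to a subsequence and to a Skorokhod representation, these vectors converge almost surely to some $(\psi,A,\zeta,B,W)$. Let $\FF$ be the usual augmentation of the filtration generated by $(\psi_t,t\wedge\zeta,B_t)$. Independence of the increments of $B^n$ from the past of $(\psi^n_t,t\wedge\zeta^n,B^n_t)$ passes to the limit, and the law of $(B^n,W^n)$ does not depend on $n$. Thus $W$ is an $\FF$-fBm. The variable $\zeta$ is a stopping time, and $\zeta>0$ almost surely by \eqref{life}. Also $A\in\C^a$.

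Put $X:=\psi+W$. By Lemma~\ref{l:dens}, all $X^n_t$ have densities bounded by $Ct^{-Hd}$, and hence so does $X_t$. Approximating by continuous functions, we deduce that for every bounded Borel $g$ with bounded support
\begin{equation}\label{conv}
\int_0^{t\wedge\zeta^n}g_r(X^n_r)\,dr\to\int_0^{t\wedge\zeta}g_r(X_r)\,dr\qquad\text{in }L_1(\Omega).
\end{equation}

\textbf{Step 4: identification of the limit.} For $n\ge m$ we have $|b^n-b^m|\le|b-b^m|\1_{G_k}+2^{-k\alpha}V$ by \eqref{V1}. Hence
\[
\eta_m:=\sup_{n\ge m}\E\int_0^{\zeta^n}|b^n_r-b^m_r|(X^n_r)\,dr\le C2^{kHd}\int_{G_k}|b-b^m|+2^{-k\alpha}.
\]
Letting $m\to\infty$ and then $k\to\infty$, we see that $\eta_m\to0$. By \eqref{conv} with $g=|b^m|$ and $g=b^m$,
\[
\E\Bigl|A_t-\int_0^{t\wedge\zeta}|b^m_r(X_r)|\,dr\Bigr|\le\eta_m,\qquad\E\Bigl|\psi_t-x-\int_0^{t\wedge\zeta}b^m_r(X_r)\,dr\Bigr|\le\eta_m.
\]
Monotone convergence gives $A_t=\int_0^{t\wedge\zeta}|b_r(X_r)|\,dr$. Dominated convergence then gives $\psi_t=x+\int_0^{t\wedge\zeta}b_r(X_r)\,dr$. By continuity, both identities hold for all $t$ simultaneously. Thus $(X,W,\zeta)$ is a subcritical local solution.
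\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ae}]
We verify condition (ii) of Theorem~\ref{th:ex}. We may assume that $\|b\|_{L_qL_p}\le1$. Choose $\gamma>H$ such that \eqref{ae} holds with $1-\gamma$ on the right-hand side. For $h=2^{-k}$, a \emph{box of generation $k$} is a set $I\times Q$, where $I$ is a dyadic interval of length $h$ and $Q$ is a cube of the grid $h^H\Z^d$. Call it \emph{bad} if $\int_{I\times Q}|b|>h^{\gamma+Hd}$.

Let $\theta_I$ be the total volume of the cubes $Q$ for which $I\times Q$ is bad. Put $n_I:=\|b\|_{L_q(I,L_p)}$, so that $\sum_In_I^q\le1$. H\"older's inequality, applied to finite unions of bad boxes, gives
\[
\theta_I\le(h^{1-1/q-\gamma}n_I)^p.
\]
We sum this over $I$ in three cases.
\begin{itemize}
\item If $p\ge q$, then $\sum_I\theta_I\le h^{p(1-\gamma-1/q)}$.
\item If $p<q$ and $Hd\ge1$, then $\sum_In_I^p\le h^{p/q-1}$, and so $\sum_I\theta_I\le h^{p(1-\gamma-1/p)}$.
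\item If $p<q$ and $Hd<1$, we use that $\theta_Ih^{-Hd}$ is an integer, so that $\theta_I\le h^{Hd}(\theta_Ih^{-Hd})^{q/p}$. This gives $\sum_I\theta_I\le h^{q(1-\gamma-(1-Hd)/q-Hd/p)}$.
\end{itemize}
In each case $\sum_I\theta_I\le h^c$ for some $c>0$.

Fix a small $\eps<c/d$. By \eqref{Xi}, the set of $x$ for which the graph of $x+W$ meets a bad box of generation $k$ has Lebesgue measure at most $\Xi h^{c-d\eps}$. Let $G_k$ be the complement of the union of all bad boxes of generations $k,k+1,\dots$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $x$ the graph of $x+W$ almost surely lies in some $G_k$.

Each cylinder $J\times\BB(y,|J|^H)$ with $2^{-j-1}<|J|\le2^{-j}$ is covered by at most $C$ boxes of generation $j$. Hence $\|b\1_{G_k}\|_{\gamma,2^{-k}}\le C$. By Lemma~\ref{l:kry}, for every $x$ and $k$ the integral of $|b|\1_{G_k}$ along $x+W$ almost surely belongs to $\C^{H+}$. This proves (ii) for almost every $x$.
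\end{proof}

\subsection{Proof of uniqueness}

The next lemma compares all processes which approximately solve an equation with a smooth drift $\beta$ on a short interval. The bound depends on $\beta$ only through its Morrey norm.

\begin{lemma}\label{l:step}
Let $H<a<\alpha<1$, $0\le s<t\le1$ and $t-s\le h\le1$. Let $\beta$ be smooth and compactly supported, with $\|\beta\|_{\alpha,h}\le2$. Let
\[
F(z):=\Phi\bigl(\Theta,(z+W_u)_{u\in[t,1]}\bigr),\qquad z\in\R^d,
\]
where $\Theta$ is $\F_s$-measurable, $|\Phi|\le1$, and $\Phi$ has a bounded continuous Fr\'echet derivative in its second argument. Let $z_0$ be $\F_s$-measurable. Then there is a number $S$ such that every $(\gamma,M)$-admissible $\psi$ on $[s,1]$ with $\psi_s=z_0$ satisfies
\[
|\E F(\psi_t)-S|\le\E\Bigl[\Xi\int_s^t(t-r)^{-a}|e_r|\,dr\Bigr]+Ch^2,\qquad e_r:=\dot\psi_r-\beta_r(\psi_r+W_r).
\]
Here $C$ and $\Xi$ do not depend on $\beta$, $F$, $z_0$, $s$, $t$ or $h$.
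\end{lemma}

\begin{proof}
\textbf{Step 1: integration by parts.} Let $k\ge0$. Let $\bt=(t_1,\dots,t_k)$ with $s<t_k<\dots<t_1<t_0:=t$, and let $\bi\in\{1,\dots,d\}^k$. Let $J_n$ be the leftmost of the longest dyadic intervals contained in $[t_n,t_{n-1}]$; its length is at least $(t_{n-1}-t_n)/4$. Define
\[
F^\bi_\bt(z):=F(z)\prod_{n=1}^k\beta^{i_n}_{t_n}(z+W_{t_n}),\qquad\HH^\bi_\bt:={}:\!\xi^{i_1}_{J_1}\cdots\xi^{i_k}_{J_k}\!:\,,
\]
where the colons denote the Wick product. For $k=0$ these are $F(z)$ and $1$.

Let $r\in(s,t_k)$, and let $J$ be the dyadic interval chosen in $[r,t_k]$. Apart from $\Theta$, the functional $F^\bi_\bt(z)$ depends only on $(z+W_u)_{u\ge t_k}$, and $\chi_J=1$ on $[t_k,1]$. So $\partial_iF^\bi_\bt=DF^\bi_\bt$, where $D$ is the derivative under the shift of $W^i$ by $\chi_J$. The recursion for Wick products reads $\HH^{(\bi,i)}_{(\bt,r)}=\xi^i_J\HH^\bi_\bt-D\HH^\bi_\bt$. Therefore \eqref{CM} gives
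\begin{equation}\label{ibp}
\E^r\bigl[\partial_iF^\bi_\bt(\psi_r)\HH^\bi_\bt\bigr]=\E^r\bigl[F^\bi_\bt(\psi_r)\HH^{(\bi,i)}_{(\bt,r)}\bigr].
\end{equation}

\textbf{Step 2: bounds on iterated integrals.} For an adapted $\R^d$-valued process $y$ put
\[
T_k(y):=\sum_{\bi,i}\int_s^t\int_{r<t_k<\dots<t_1<t}\E\bigl[y^i_r\,F^\bi_\bt(\psi_r)\HH^{(\bi,i)}_{(\bt,r)}\bigr]\,d\bt\,dr.
\]
Write $t_{k+1}:=r$. By \eqref{Xi} and the bound $C|J|^{-H}|J'|^{-H}$ on the covariances of $\xi_J$ and $\xi_{J'}$,
\[
|\HH^{(\bi,i)}_{(\bt,r)}|\le\Xi\prod_{n=1}^{k+1}(t_{n-1}-t_n)^{-a},
\]
where $\Xi$ may depend on $k$. Fix $\alpha'\in(a,\alpha)$. Let $\Lambda_r$ be the variable of Lemma~\ref{l:kry} for the function $\beta$ and the process $(\psi_r+W_u)_{u\in[r,1]}$. We integrate in $t_1,\dots,t_k$, in this order, using Lemma~\ref{l:el} each time. The result is
\[
\int|F^\bi_\bt(\psi_r)\HH^{(\bi,i)}_{(\bt,r)}|\,d\bt\le\Xi\,(\Lambda_rh^{\alpha'-a})^k(t-r)^{-a}.
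\]
Condition on $\F_r$, and use $\Xi\Lambda_r^k\le\Xi^2+\Lambda_r^{2k}$ together with Lemma~\ref{l:kry}. Since $y$ is adapted, we get
\begin{equation}\label{Tk}
|T_k(y)|\le h^{k(\alpha'-a)}\,\E\Bigl[\Xi\int_s^t(t-r)^{-a}|y_r|\,dr\Bigr].
\end{equation}
The integrals converge absolutely whenever the right-hand side is finite. For $y=e$ we may assume that it is.

\textbf{Step 3: the expansion.} Put
\[
R_k:=\sum_\bi\int_{s<t_k<\dots<t_1<t}\E\bigl[F^\bi_\bt(\psi_{t_k})\HH^\bi_\bt\bigr]\,d\bt,
\]
so that $R_0=\E F(\psi_t)$. Let $S_k$ be the same expression with $z_0$ in place of $\psi_{t_k}$. Both are finite, since $\beta$ is bounded. With $\bar\beta_r:=\beta_r(\psi_r+W_r)$ we have $R_{k+1}=T_k(\bar\beta)$. The chain rule on $[s,t_k]$ and \eqref{ibp} give
\[
R_k=S_k+T_k(\dot\psi)=S_k+T_k(e)+R_{k+1}.
\]
Choose $N$ with $N(\alpha'-a)\ge2$, and put $S:=\sum_{k=0}^NS_k$. Then
\[
\E F(\psi_t)-S=\sum_{k=0}^NT_k(e)+T_N(\bar\beta).
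\]
By Lemma~\ref{l:kry} for $\psi+W$ and Lemma~\ref{l:el}, $\E[\Xi\int_s^t(t-r)^{-a}|\bar\beta_r|\,dr]\le C$. The lemma now follows from \eqref{Tk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:un}]
(i). Fix $\gamma\in(H,1)$, $M\ge1$ and $H<a<\alpha<\gamma$. Define $\tau$ and $\tau'$ for the two solutions by \eqref{tau}. Let $h=2^{-k}$ be small.

\textbf{Step 1: a common smooth drift.} Let $G$ and $G'$ be the sets given by Lemma~\ref{l:loc} for the two solutions and $f=|b|$. Then $\|b\1_{G\cup G'}\|_{\alpha,h}\le2$. We truncate $b\1_{G\cup G'}$ at a high level and then mollify it in space and time. Neither operation increases the Morrey norm. By dominated convergence and the existence of densities, we obtain a smooth compactly supported $\beta$ with $\|\beta\|_{\alpha,h}\le2$ such that
\[
e_r:=(b_r-\beta_r)(X_r)\1_{r<\tau}\qquad\text{satisfies}\qquad\E\int_0^1|e_r|\,dr\le2h^\alpha,
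\]
and the same holds for the second solution.

By \eqref{tau} and Lemma~\ref{l:kry}, the $L_2(\Omega)$-norm of $\int_0^1|e_r|\,dr$ is at most $C/h$. Fix $\eps\in(0,\alpha-a)$. Splitting according to whether $\Xi\le h^{-\eps}$, we get
\begin{equation}\label{err}
\E\Bigl[\Xi\int_0^1|e_r|\,dr\Bigr]\le Ch^{\alpha-\eps}.
\end{equation}

\textbf{Step 2: replacing the drift on one interval.} For $\theta\in(0,h]$ let $\pi$ be the grid $u_0:=0$, $u_j:=\theta+(j-1)h$, $1\le j\le n:=1/h$. Let $Y^j$ be the unique solution of
\[
Y^j_t=x+\int_0^t\bigl(\beta_r(Y^j_r)+e_r\1_{r\le u_j}\bigr)\,dr+W_t,
\]
and put $\psi^j:=Y^j-W$. Thus $Y^j=X$ up to time $\tau\wedge u_j$, and $Y^j$ has drift $\beta$ afterwards.

Let $\Psi$ be a smooth compactly supported function on $(\R^d)^{n+1}$ with $|\Psi|\le1$. Fix $j<n$ and write $[s,t]:=[u_j,u_{j+1}]$. The processes $Y^j$ and $Y^{j+1}$ agree up to time $s$. On $[t,1]$ each of them is the image of its own path $\psi^i_t+W$ under the solution map of the equation with drift $\beta$. This map has a bounded continuous derivative. Hence
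\[
\Psi(Y^i|_\pi)=F(\psi^i_t),\qquad i\in\{j,j+1\},
\]
for a single $F$ of the form required in Lemma~\ref{l:step}.

The process $\psi^i$ need not be admissible, so we stop it. Let $\vartheta$ be the first $u\in[s,t]$ at which the $\C^a([s,u])$-seminorm of $\int_s^\cdot|\beta_r(Y^i_r)|\,dr$ equals $1$, with $\vartheta:=t$ if there is no such $u$. Then $\wt\psi:=\psi^i_{\cdot\wedge\vartheta}$ is $(a,M+1)$-admissible on $[s,1]$. Take $\alpha'\in(a,\alpha)$, and let $\Lambda$ be the variable of Lemma~\ref{l:kry} for $\beta$ and $\wt\psi+W$. On $\{\vartheta<t\}$ we have $\Lambda h^{\alpha'-a}\ge1$, so $\P(\vartheta<t)\le Ch^4$. In particular, $|\E F(\psi^i_t)-\E F(\wt\psi_t)|\le Ch^4$.

Apply Lemma~\ref{l:step} to $\wt\psi$. Before $\vartheta$ its error process is $e$ or $0$. After $\vartheta$ it is $-\beta_r(\wt\psi_r+W_r)$, and by Lemma~\ref{l:el} this part contributes at most $\E[\Xi\Lambda\1_{\vartheta<t}]\le Ch^2$. The number $S$ is the same for $i=j$ and $i=j+1$. Therefore
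\[
|\E\Psi(Y^{j+1}|_\pi)-\E\Psi(Y^j|_\pi)|\le\E\Bigl[\Xi\int_{u_j}^{u_{j+1}}(u_{j+1}-r)^{-a}|e_r|\,dr\Bigr]+Ch^2.
\]

\textbf{Step 3: summation.} Summing over $j$ and taking the supremum over $\Psi$, we obtain
\[
d_{TV}\bigl(\operatorname{Law}(Y^n|_\pi),\operatorname{Law}(Y^0|_\pi)\bigr)\le\sum_{j<n}\E\Bigl[\Xi\int_{u_j}^{u_{j+1}}(u_{j+1}-r)^{-a}|e_r|\,dr\Bigr]+Ch.
\]
For fixed $r$, the average over $\theta\in(0,h]$ of $\sum_j\1_{u_j\le r<u_{j+1}}(u_{j+1}-r)^{-a}$ is at most $Ch^{-a}$. By \eqref{err}, the average of the right-hand side is therefore at most $Ch^{\alpha-\eps-a}$. The same bound holds for the processes $Y'^{\,j}$ built from the second solution. Moreover, $Y^0$ and $Y'^{\,0}$ have the same law, since both solve the equation with drift $\beta$. So for some $\theta$,
\begin{equation}\label{TV}
d_{TV}\bigl(\operatorname{Law}(Y^n|_\pi),\operatorname{Law}(Y'^{\,n}|_\pi)\bigr)\le Ch^{\alpha-\eps-a}.
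\end{equation}

\textbf{Step 4: the coupling.} Take a maximal coupling of the two laws in \eqref{TV}. Using regular conditional distributions, extend it to a coupling of $(X,\zeta,\tau,Y^n)$ and $(X',\zeta',\tau',Y'^{\,n})$. Outside an event of probability at most
\[
Ch^{\alpha-\eps-a}+\P(\tau\ne\zeta)+\P(\tau'\ne\zeta'),
\]
we have $X=X'$ on $\pi\cap[0,\zeta\wedge\zeta']$. In that case
\[
\Delta:=1\wedge\sup_{t\le\zeta\wedge\zeta'}|X_t-X'_t|
\]
is at most the sum of the moduli of continuity of $X$ and $X'$ at $h$. Let $h\to0$, and then $\gamma\downarrow H$ and $M\to\infty$. We find that the infimum of $\E\Delta$ over all couplings of the laws of $(X,\zeta)$ and $(X',\zeta')$ is zero. The set of couplings is weakly compact, and $\Delta$ is a bounded continuous function of $(X,\zeta,X',\zeta')$. So the infimum is attained, which proves (i).

(ii). Let $X$ and $X'$ be subcritical weak solutions on the same filtered space with the same noise. Since $X-X'$ is absolutely continuous, $X\vee X'$ also solves \eqref{sde}. It is subcritical, because $|b_r(X_r\vee X'_r)|\le|b_r(X_r)|+|b_r(X'_r)|$. By (i), the processes $X$, $X'$ and $X\vee X'$ have the same law. Hence $X=X\vee X'=X'$ almost surely.
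\end{proof}

\appendix
\section{Appendix}

\begin{proposition}\label{p:CM}
For $J=[u,u']\subset[0,1]$ there is $v_J\in L_2([0,1])$ such that $\chi_J(t)=\int_0^tK_H(t,r)v_J(r)\,dr$ for $t\in[0,1]$, $v_J=0$ on $[0,u]$, and $\|v_J\|_{L_2}\le C|J|^{-H}$.
\end{proposition}

\begin{proof}
Let $g=\sum_ic_i\1_{[0,t_i]}$. By the spectral representation of fBm,
\[
\Bigl\|\sum_ic_iK_H(t_i,\cdot)\Bigr\|_{L_2}^2=c_H\int_\R|\hat g(\lambda)|^2|\lambda|^{1-2H}\,d\lambda.
\]
We have $\sum_ic_i\chi_J(t_i)=\int g\chi_J'$, and $\int|\widehat{\chi_J'}(\lambda)|^2|\lambda|^{2H-1}d\lambda=C|J|^{-2H}$ by scaling. Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
\Bigl|\sum_ic_i\chi_J(t_i)\Bigr|\le C|J|^{-H}\Bigl\|\sum_ic_iK_H(t_i,\cdot)\Bigr\|_{L_2}.
\]
The Riesz representation theorem now provides $v_J$. The functions $K_H(t,\cdot)$, $t\le u$, span a dense subspace of $L_2([0,u])$, because $W$ and $B$ generate the same filtration \cite[Section~5.1]{Nu}. Since $\chi_J=0$ on $[0,u]$, it follows that $v_J=0$ there.
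\end{proof}

\begin{lemma}\label{l:el}
Let $0\le a<\alpha$, and let $\mu$ be a measure with $\mu(J)\le L|J|^\alpha$ for all intervals $J\subset[s,t]$. Then, with $C=C(a,\alpha)$,
\[
\int_s^t(t-r)^{-a}\mu(dr)\le CL(t-s)^{\alpha-a},\qquad\int_s^t(t-r)^{-a}(r-s)^{-a}\mu(dr)\le CL(t-s)^{\alpha-2a}.
\]
\end{lemma}

\begin{proof}
For the first bound, sum over the dyadic ranges of $t-r$. For the second, split $[s,t]$ at its midpoint and apply the first bound or its mirror image to each half.
\end{proof}

\begin{lemma}[Garsia's inequality]\label{l:gar}
Let $A$ be a bounded, adapted, nondecreasing, absolutely continuous process on $[u,t]$ with $A_u=0$. Suppose that $Y\ge0$ and $\E^r(A_t-A_r)\le\E^rY$ for all $r\in[u,t]$. Then $\E^uA_t^m\le m^m\E^uY^m$ for all $m\ge2$.
\end{lemma}

\begin{proof}
We have $A_t^m=m(m-1)\int_u^tA_r^{m-2}(A_t-A_r)\dot A_r\,dr$. Conditioning on $\F_r$ under the integral gives $\E^uA_t^m\le m\,\E^u[YA_t^{m-1}]$. H\"older's inequality completes the proof.
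\end{proof}

\end{document}
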